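\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Discontinuous almost complex structures]{The Newlander--Nirenberg theorem for discontinuous almost complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct holomorphic coordinates for almost complex structures with vanishing Nijenhuis tensor which are bounded, have vanishing mean oscillation, and belong to $H^s$ for some $s>\frac12$. The coordinates and their inverses lie in $W^{1,q}$ for every finite $q$. Together with two counterexamples, this determines the Sobolev thresholds for the Newlander--Nirenberg theorem in complex dimension $n\geq2$: it holds in $L^\infty\cap W^{1,p}$ exactly when $p\geq 2n$, in $C^0\cap W^{1,p}$ exactly when $p>1$, and in $C^0\cap H^s$ exactly when $s>\frac12$. The proof carries the method of Lamm and Simon for the Ricci DeTurck flow of $W^{2,2}$-metrics over to a flow of almost complex structures. As an application, a closed manifold with such a structure is diffeomorphic to a complex manifold.
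\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper determines how much Sobolev regularity an almost complex structure needs in order that the vanishing of its Nijenhuis tensor produces holomorphic coordinates. The coordinates are obtained from a parabolic flow whose initial values may be discontinuous.

Let $m=2n$, and let $J$ be a field of endomorphisms on an open subset of $\R^m$ with $J^2=-I$. Its Nijenhuis tensor is $N=N(J)=\cB(J,\pa J)$, where
\begin{equation}\label{nij}
\cB(A,\pa J)(X,Y)=(\pa_{AX}J)Y-(\pa_{AY}J)X-A(\pa_XJ)Y+A(\pa_YJ)X .
\end{equation}
This is a distribution if $J\in H^{1/2}_\loc$, and an $L^1_\loc$ function if $J\in L^\infty_\loc\cap W^{1,1}_\loc$. Mollification shows that the two meanings agree when both apply, and that they do not depend on the choice of smooth coordinates. A function $u\in W^{1,1}_\loc$ is \emph{$J$-holomorphic} if $du\circ J=\ii du$ almost everywhere.

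For smooth $J$ we put $g(X,Y)=\frac12(\langle X,Y\rangle+\langle JX,JY\rangle)$, and we write $\dv\alpha=g^{ij}(\pa_i\alpha)(e_j,\cdot)$ for a vector valued form $\alpha$. The flow we use is
\begin{equation}\label{flow}
\pa_tJ=\cL_VJ+E,\qquad V=-J\dv J,\quad E=\tfrac12(H+JHJ),\quad H=J\dv N .
\end{equation}
The Lie derivative plays the part of the gauge term of DeTurck \cite{DeT}. It is removed by the diffeomorphisms solving
\begin{equation}\label{ode}
\pa_t\Phi_t(x)=-V(\Phi_t(x),t),\qquad \Phi_1(x)=x .
\end{equation}
Flows of almost complex structures driven by the divergence of $N$ occur in the work of Streets and Tian \cite{ST}.

For $n=1$ holomorphic coordinates exist for every bounded measurable $J$ \cite{Mo,AB}. For $n\geq2$ and sufficiently differentiable $J$, they exist if and only if $N(J)=0$, by the theorem of Newlander and Nirenberg \cite{NN}. The required regularity was lowered, and that of the coordinates improved, in \cite{NW,Ma,We,Str}, among other papers. The work closest to ours is that of Hill and Taylor \cite{HT}. They treat a scale of H\"older continuous structures which includes $C^r$ for $r>\frac12$ and $W^{1,p}$ for $p>2n$. The corresponding problem for connections on bundles over K\"ahler surfaces is studied at critical regularity in \cite{PR}. For almost complex structures with $n\geq2$, all results known to us assume H\"older continuity. This leaves open the critical class $L^\infty\cap W^{1,2n}$, as well as continuous structures in $W^{1,p}$ with $p\leq2n$, or in $H^s$. We settle these cases, including their endpoints.

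Our method comes from Lamm and Simon \cite{LS}, who start the Ricci DeTurck flow from bounded, possibly discontinuous $W^{2,2}$-metrics in dimension four. Three of their ideas are used here.
\begin{itemize}
\item The data need not be close to a smooth object in $L^\infty$. If a scale invariant quantity is small, then the $L^\infty$ bound can be recovered from local averages and a gradient estimate \cite[Theorem 4.2]{LS}.
\item A coefficient $\ep/t$ in a differential inequality costs only a small power of $t$ \cite[Lemma C.1]{LS}.
\item The gauge should be normalised at a positive time. An $L^1$ bound then makes it converge, as $t\searrow0$, to a homeomorphism in $W^{1,q}$ \cite[Theorems 7.1, 8.3 and 9.1]{LS}.
\end{itemize}
Related arguments have been applied to weak lower bounds on scalar curvature, see \cite{JSZ,LT,BG,LLS}. Our small quantity is the mean oscillation, and we propagate it with Carleson measures, as is done for other equations in \cite{KT,KL,Wa}. The observation that $N(J)=0$ is elliptic modulo diffeomorphisms goes back to Malgrange \cite{Ma}.

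We end the introduction with a discontinuous structure to which our results apply. Let $J_{\rm st}$ be the standard structure, and let $P\neq0$ be a matrix anticommuting with it. Put $h(x)=\sin\log\log(1/|x|)$. The map $x\mapsto e^{h(x)P}x$ is a local diffeomorphism on a small punctured ball. The pullback $J$ of $J_{\rm st}$ satisfies
\[
J=J_{\rm st}e^{2hP}+o(1)\quad\text{as }x\to0,\qquad |\pa J|\leq \frac{C}{|x|\,|\log|x||}.
\]
Hence $J\in L^\infty\cap W^{1,2n}$ and $N(J)=0$, but $J$ has no limit at the origin.

\section{Main results}
We write $Q_r=(-r,r)^m$ and $\T=\R^m/4\mathbb Z^m$, and identify functions on $\T$ with periodic functions. The mean of $u$ over a set $Q$ is denoted by $u_Q$, and
\[
[u]_*=\sup_Q\Big(\fint_Q|u-u_Q|^2\Big)^{1/2},
\]
where the supremum is over all cubes parallel to the axes. A tensor on a manifold is in $\VMO_\loc$ if, in smooth coordinates, its mean oscillation tends to zero with the size of $Q$, uniformly on compact sets.

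\begin{thm}\label{main}
Let $M$ be a smooth manifold of dimension $2n$. Let $J$ be an almost complex structure on $M$ with
\[
J\in L^\infty_\loc\cap\VMO_\loc\cap H^s_\loc\ \text{ for some } s>\tfrac12,\qquad N(J)=0 .
\]
Then the topological manifold $M$ carries the structure $X$ of a complex manifold with the following properties.
\begin{itemize}
\item[(i)] Every holomorphic chart $f$ of $X$ is $J$-holomorphic, and $f$ and $f^{-1}$ are in $W^{1,q}_\loc$ for all $q<\infty$.
\item[(ii)] For any $p>1$, a function in $W^{1,p}_\loc$ on an open set is $J$-holomorphic if and only if it agrees almost everywhere with a holomorphic function of $X$. In particular $X$ is determined by $J$.
\item[(iii)] If $M$ is closed, then the identity is a uniform limit of diffeomorphisms $M\to X$. In particular $M$ admits a smooth integrable almost complex structure.
\end{itemize}
\end{thm}
\begin{proof}
Parts (i) and (ii) are proved in Section \ref{gaugesec}, and (iii) in Section \ref{appsec}.
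\end{proof}

We say that \emph{the Newlander--Nirenberg theorem holds} in a class if, for each $J$ in the class with $N(J)=0$, every point has a neighbourhood with a $J$-holomorphic homeomorphism onto an open subset of $\C^n$ which lies in $W^{1,q}$ for some $q>1$.

\begin{thm}\label{sharp}
Let $n\geq2$, $p\geq1$ and $s\geq\frac12$. The Newlander--Nirenberg theorem holds
\begin{itemize}
\item[(i)] in $L^\infty\cap W^{1,p}$ if and only if $p\geq2n$,
\item[(ii)] in $C^0\cap W^{1,p}$ if and only if $p>1$,
\item[(iii)] in $C^0\cap H^s$ if and only if $s>\frac12$.
\end{itemize}
\end{thm}
\begin{proof}
Continuous functions are in $\VMO_\loc$, and so are functions in $W^{1,2n}$, by the Poincar\'e inequality. If $J\in L^\infty\cap W^{1,p}$ with $1<p\leq2$, then locally $\int|J(x+y)-J(x)|^2dx\leq C|y|^p$, so $J\in H^s_\loc$ for all $s<p/2$. Thus the positive statements follow from Theorem \ref{main}. The negative ones are Theorems \ref{inversion} and \ref{cantor}.
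\end{proof}

Theorem \ref{main} rests on the next two theorems. From now on $\frac12<s<1$, which is no restriction. Constants $C$ and $C_k$ depend only on $n$, on the bound $a$ below, and on the index. Constants $K$ may also depend on $s$, $q$ and $J_0$. No constant depends on $t$ or on the mollification parameter $\si$.

\begin{thm}\label{flowthm}
For every $a>1$ there is an $\ep_0=\ep_0(n,a,s)>0$ with the following property. Let $J_0\in H^s(\T)$ satisfy
\begin{equation}\label{data}
J_0^2=-I,\qquad |J_0|\leq a,\qquad [J_0]_*\leq\ep\leq\ep_0 .
\end{equation}
Then there is a smooth solution $J(t)$ of \eqref{flow} on $\T\times(0,1]$ such that
\begin{align}
&J(t)^2=-I,\qquad |J(t)|\leq a+2, \tag{${\rm a}_t$}\label{at}\\
&|\pa^kJ(t)|\leq C_k\,\ep\,t^{-k/2}\quad\text{for all }k\geq1, \tag{${\rm b}_t$}\label{bt}\\
&J(t)\to J_0\ \text{ in }L^2(\T)\text{ as }t\searrow0, \tag{${\rm c}_t$}\label{ct}\\
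&\int_\T\big(|\pa^2J(t)|+|\pa J(t)|^2\big)\leq Kt^{-15/16}. \tag{${\rm d}_t$}\label{dt}
\end{align}
If moreover $N(J_0)=0$ on $Q_1$, then
\begin{equation}
\sup_{Q_{1/2}}|\pa^jN(J(t))|\leq K_{j,k}\,t^k\quad\text{for all }j,k\geq0. \tag{${\rm e}_t$}\label{et}
\end{equation}
\end{thm}
\begin{proof}
See Section \ref{existsec} for \eqref{at}--\eqref{dt}, and Section \ref{intsec} for \eqref{et}.
\end{proof}

\begin{thm}\label{gaugethm}
For every $q\geq2$ there is an $\ep_1=\ep_1(n,a,s,q)\in(0,\ep_0]$ with the following property. Let $J_0$ be as in Theorem \ref{flowthm}, with $\ep\leq\ep_1$ and $N(J_0)=0$ on $Q_1$. Let $\Phi_t$ solve \eqref{ode}, and put $W_t=\Phi_t^{-1}$.
\begin{itemize}
\item[(i)] As $t\searrow0$, the maps $\Phi_t$ and $W_t$ converge uniformly to mutually inverse homeomorphisms $\Phi_0$ and $W_0$ of $\T$. All these maps move points by at most $\frac18$.
\item[(ii)] The maps $\Phi_t$ and $W_t$, $0\leq t\leq1$, are uniformly bounded in $W^{1,q}$.
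\item[(iii)] On $Q_{1/4}$, the structures $\hat J(t)=\Phi_t^*J(t)$ converge in $C^\infty$ to a smooth integrable structure $\hat J_0$.
\item[(iv)] Let $U\subset Q_{1/4}$ be open. If $v$ is $\hat J_0$-holomorphic on $U$, then $v\circ W_0$ is $J_0$-holomorphic. Conversely, every $J_0$-holomorphic function in $W^{1,1+1/q}_\loc(\Phi_0(U))$ is almost everywhere of this form.
\end{itemize}
\end{thm}
\begin{proof}
The proof is given in Section \ref{gaugesec}.
\end{proof}

\section{Outline of the paper}
Section \ref{evosec} shows that \eqref{flow} is strictly parabolic, and that $N$ solves a linear homogeneous equation along it. Section \ref{apriorisec} contains the a priori estimates for smooth solutions. In Section \ref{existsec} we mollify the data and pass to the limit.

Since the problem is local, we have to extend the data, and the extension is not integrable. So $N$ does not remain zero under the flow. We show in Section \ref{intsec} that it vanishes to infinite order at $t=0$ in the region where it vanished initially. In Section \ref{gaugesec} we see that this suffices: the derivatives of $\Phi_t$ grow only polynomially in $1/t$, so that $\Phi_t^*J(t)$ has a smooth limit. Section \ref{appsec} treats closed manifolds, and Section \ref{countersec} contains the counterexamples. A linear estimate which is needed several times is proved in Appendix \ref{linapp}.

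\section{Evolution equations}\label{evosec}
We write $S*T$ for any bilinear expression whose coefficients are smooth functions of $J$.

\begin{lemma}\label{evolemma}
For a smooth almost complex structure $J$, the right hand side of \eqref{flow} anticommutes with $J$, and \eqref{flow} has the form
\begin{equation}\label{para}
\pa_tJ=g^{ij}\pa_i\pa_jJ+\pa J*\pa J .
\end{equation}
Along any smooth solution we have
\begin{equation}\label{Nevo}
\pa_tN=g^{ij}\pa_i\pa_jN+\pa J*\pa N+(\pa^2J+\pa J*\pa J)*N .
\end{equation}
\end{lemma}
\begin{proof}
The term $\cL_VJ$ anticommutes with $J$ because $J^2=-I$, and $E$ does so by its definition. For a vector valued form $\alpha$ put
\[
d''\alpha=\sum_jdx^j\wedge\big(\pa_j\alpha+J\,\pa_{Je_j}\alpha\big),
\]
where the first $J$ acts on the values. Both $d''$ and $\dv$ commute with multiplication by $J$, up to terms $\pa J*\alpha$. Since $J$ is skew with respect to $g$, we have $g^{ij}J^k_j\pa_i\pa_k=0$. The anticommutation rule for exterior and interior products therefore gives
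\begin{equation}\label{cartan}
d''\dv\alpha+\dv d''\alpha=g^{ij}\pa_i\pa_j\alpha+\pa J*\pa\alpha .
\end{equation}
From the definitions,
\[
N=-Jd''J,\qquad \cL_VJ=Jd''V+\pa_VJ .
\]
Differentiating the identity $N(X,JY)=-JN(X,Y)$ gives $HJ=-JH+\pa J*N$, and hence
\begin{equation}\label{Eform}
E=J\dv N+\pa J*N .
\end{equation}
Up to terms $\pa J*\pa J$ we thus have $\cL_VJ=d''\dv J$ and $E=\dv d''J$. Now \eqref{para} follows from \eqref{cartan}.

By \eqref{nij}, the linearisation of $N$ in a direction $\dot J$ is $-Jd''\dot J+\pa J*\dot J$. In the direction $\cL_VJ$ it equals $\cL_VN$, because $N$ is natural under diffeomorphisms. Using \eqref{Eform} we get
\[
\pa_tN=\cL_VN-Jd''E+\pa J*E=d''\dv N+\pa J*\pa N+(\pa^2J+\pa J*\pa J)*N .
\]
In terms of the Fr\"olicher--Nijenhuis bracket, $N=\frac12[J,J]$, and the graded Jacobi identity gives $[J,N]=0$; see \cite[Section 8]{KMS}. In coordinates, the terms of $[J,N]$ which contain a derivative of $N$ are
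\[
\sum_jdx^j\wedge(\pa_{Je_j}N-J\pa_jN)=-Jd''N,
\]
and the others are of the form $\pa J*N$. Hence $d''N=\pa J*N$. Now \eqref{cartan} with $\alpha=N$ gives \eqref{Nevo}.
\end{proof}

Given smooth initial data $J(0)$ on $\T$, write $J=e^AJ(0)e^{-A}$ with $A$ small and anticommuting with $J(0)$. By Lemma \ref{evolemma}, the flow becomes a strictly parabolic quasilinear system for the section $A$ of a vector bundle over $\T$. So there is a smooth solution for a short time, and it continues as long as $J$ and its derivatives stay bounded.

\section{$L^\infty$- and $C^1$-estimates of the flow}\label{apriorisec}
\begin{thm}\label{apriori}
There is an $\ep_2(n,a)>0$ such that the following holds. If $J(0)$ is a smooth almost complex structure on $\T$ with $|J(0)|\leq a$ and $[J(0)]_*\leq\ep\leq\ep_2$, then the solution of \eqref{flow} exists for all $t>0$, and
\[
|J(t)|\leq a+1,\qquad |\pa^kJ(t)|\leq C_k\,\ep\,t^{-k/2}\quad\text{for all }k\geq1 .
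\]
\end{thm}
\begin{proof}
Let $\ep\leq\de\leq1$. By smoothness there is a $T>0$ such that, for all $x$ and all $t\in(0,T]$,
\begin{equation}\label{boot}
\begin{gathered}
|J(x,t)-J(0)_{B(x,\sqrt t)}|\leq\de,\qquad \sqrt t\,|\pa J(x,t)|\leq\de,\\
\int_0^t\!\int_{B(x,\sqrt t)}|\pa J|^2\leq\de^2t^{m/2}.
\end{gathered}
\end{equation}
The first inequality gives $|J|\leq a+1$, so the ellipticity and the coefficients of \eqref{para} are controlled. We show that \eqref{boot} improves itself at any given $(x,t)$ with $t\leq T$. After a translation and a parabolic scaling we may assume $(x,t)=(0,1)$. We work on $\R^m$, so the change of period plays no role.

Put $c=J(0)_{B(0,1)}$ and $\phi=\exp(-\sqrt{1+|x|^2})$, so that $|\pa\phi|\leq\phi$. We test \eqref{para} with $\phi(J-c)$ and integrate by parts. Young's inequality yields
\begin{equation}\label{energy}
\frac d{dt}\int\phi|J-c|^2+\frac1C\int\phi|\pa J|^2\leq C\int\phi|J-c|^2+C\int\phi|J-c|\,|\pa J|^2 .
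\end{equation}
The last term cannot be absorbed, since $J-c$ is not pointwise small. To estimate it, let $d\nu=|\pa J|^2dx\,dt$ on $\R^m\times(0,1)$. By \eqref{boot} this is a Carleson measure, and Carleson's inequality \cite[Chapter II, Section 2]{St} gives
\[
\int|h_{B(x,\sqrt t)}|^2\,d\nu\leq C\de^2\int_{\R^m}h^2\quad\text{for all }h\in L^2(\R^m).
\]
Given $y\in\R^m$, take $h=|J(0)-c|$ on $B(y,2)$ and $h=0$ elsewhere. Comparing means along a chain of unit balls, we find $\|h\|_{L^2}\leq C\ep(1+|y|)$. On $B(y,1)\times(0,1)$ we have $|J-c|\leq\de+h_{B(x,\sqrt t)}$, by \eqref{boot}. The Cauchy--Schwarz inequality therefore gives
\[
\int_0^1\!\int_{B(y,1)}|J-c|\,|\pa J|^2\leq C\de^3+C\de^2\ep(1+|y|)\leq C\de^3(1+|y|).
\]
Summing over a cover of $\R^m$ by unit balls, we see that the time integral of the last term in \eqref{energy} is at most $C\de^3$. In the same way $\int\phi|J(0)-c|^2\leq C\ep^2$. By Gronwall's lemma,
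\begin{equation}\label{L2small}
\sup_{t\leq1}\int\phi|J-c|^2+\int_0^1\!\int\phi|\pa J|^2\leq C(\ep^2+\de^3).
\end{equation}

On $B(0,1)\times[\frac12,1]$ the gradient of $J$ is bounded by \eqref{boot}. The system \eqref{para} has diagonal principal part, so interior estimates \cite{LSU} bound all derivatives of $J$ on a smaller cylinder; compare \cite[Lemma 4.1]{LS}. There $w=J-c$ solves the linear system $\pa_tw=g^{ij}\pa_i\pa_jw+\pa J*\pa w$, whose coefficients are now controlled in every $C^k$. Linear interior estimates and \eqref{L2small} give
\begin{equation}\label{ptsmall}
|\pa^k(J-c)|(0,1)\leq C_k(\ep+\de^{3/2})\quad\text{for all }k\geq0 .
\end{equation}
By \eqref{L2small} and \eqref{ptsmall}, the inequalities \eqref{boot} hold with $C'(\ep+\de^{3/2})$ in place of $\de$, where $C'=C'(n,a)\geq1$. We choose $\de=4C'\ep$, with $\ep$ so small that $C'\de^{1/2}\leq\frac14$. Then \eqref{boot} holds with $\de/2$. By continuity it holds as long as the solution exists. Now \eqref{ptsmall} gives the derivative estimates, and hence existence for all time.
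\end{proof}

\section{Existence and regularity}\label{existsec}
Let $J_0\in H^s(\T)$ satisfy \eqref{data}. Let $\varphi_\si$ be a standard mollifier supported in $B(0,\si)$, where $\si=2^{-j}$ and $j\geq4$. Put
\[
\bar J=J_0*\varphi_\si,\qquad \omega(x)^2=\fint_{B(x,\si)}|J_0-\bar J(x)|^2 .
\]
Then
\begin{equation}\label{osc}
\omega\leq C\ep,\qquad \|\omega\|_{L^2}+\|\bar J-J_0\|_{L^2}\leq K\si^s,\qquad |\pa^k\bar J|\leq C_k\si^{-k}\omega\quad(k\geq1).
\end{equation}
As in \cite{BN}, we retract the mollification onto the target. Since $J_0^2=-I$,
\[
S(x):=\bar J(x)^2+I=-\int\varphi_\si(x-y)\big(J_0(y)-\bar J(x)\big)^2dy .
\]
Hence $|S|+\si|\pa S|\leq C\omega^2$. For small $\ep$ we may define
\[
J_\si=\bar J\,(I-S)^{-1/2}
\]
by the power series. This is a smooth function of $\bar J$, it satisfies $J_\si^2=-I$, and
\begin{equation}\label{retract}
|J_\si-\bar J|+\si|\pa(J_\si-\bar J)|\leq C\omega^2,\qquad |\pa^kJ_\si|\leq C_k\si^{-k}\omega\quad(k\geq1).
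\end{equation}
In particular $|J_\si|\leq a+1$ and $[J_\si]_*\leq C\ep$. Let $J^\si(t)$ be the solution starting from $J_\si$, given by Theorem \ref{apriori}. It satisfies \eqref{at} and \eqref{bt}.

\begin{lemma}\label{shift}
For small $\ep$ we have $|\pa^kJ^\si(t)|\leq C\ep\,(t+\si^2)^{-k/2}$ for $k=1,2$.
\end{lemma}
\begin{proof}
Only $t\leq\si^2$ has to be considered, and we scale so that $\si=1$. The function $G=|\pa J^\si|^2+|\pa^2J^\si|^2$ is initially at most $C\ep^2$. Differentiating \eqref{para} and using Young's inequality, we find $\pa_tG\leq g^{ij}\pa_i\pa_jG+CG$ as long as $G\leq1$. The claim follows from the maximum principle.
\end{proof}

\begin{proof}[Proof of \eqref{at}--\eqref{dt} in Theorem \ref{flowthm}]
By \eqref{para} and Lemma \ref{shift}, both $w=J^\si-J^{\si/2}$ and $w=\pa_kJ^\si$ satisfy the hypothesis of Lemma \ref{linear} with $\de=C\ep$. We apply that lemma with $p=2$ and $\phi=1$, and take $\ep$ so small that $\gamma\leq\frac14$. With \eqref{osc} and \eqref{retract} we get
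\[
\|J^\si(t)-J^{\si/2}(t)\|_{L^2}+\si\|\pa J^\si(t)\|_{L^2}\leq K(1+t/\si^2)^{1/8}\si^s .
\]
Since $s>\frac14$, the right hand side is summable over dyadic $\si$. So $J^\si(t)$ converges in $L^2$ to a limit $J(t)$ as $\si\to0$, and
\begin{equation}\label{close}
\|J(t)-J^\si(t)\|_{L^2}+\si\|\pa J^\si(t)\|_{L^2}\leq K\si^s\quad\text{for }t\leq\si^2 .
\end{equation}
By the derivative estimates the convergence is smooth for $t>0$. Thus $J(t)$ solves \eqref{flow} and satisfies \eqref{at} and \eqref{bt}. Letting first $t\to0$ and then $\si\to0$ in \eqref{close} gives \eqref{ct}.

For \eqref{dt} it is enough to consider small $t$. Choose $\si$ with $\si^2/4<t\leq\si^2$. We apply the inequality $\|\pa w\|_{L^2}^2\leq C\|w\|_{L^2}\|\pa^2w\|_{L^2}$ first to $w=J(t)-J^\si(t)$ and then to $w=\pa J(t)$. With \eqref{close} and \eqref{bt} this gives
\[
\|\pa J(t)\|_{L^2}\leq K\si^{s/2-1},\qquad \|\pa^2J(t)\|_{L^2}\leq K\si^{s/4-2}.
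\]
As $s>\frac12$, the estimate \eqref{dt} follows.
\end{proof}

\section{Preservation of integrability}\label{intsec}
We now assume that $N(J_0)=0$ on $Q_1$. The following commutator estimate, in the spirit of \cite{CET}, is where the threshold $s=\frac12$ arises.

\begin{lemma}\label{comm}
We have $\int_{Q_{3/4}}|N(J_\si)|\leq K\si^{2s-1}$.
\end{lemma}
\begin{proof}
By \eqref{retract}, $|N(J_\si)-\cB(\bar J,\pa\bar J)|\leq C\omega^2/\si$, and the integral of this is at most $K\si^{2s-1}$. Let $x\in Q_{3/4}$. Testing the equation $\cB(J_0,\pa J_0)=0$ with $\varphi_\si(x-\cdot)$, we obtain
\[
\cB(\bar J,\pa\bar J)(x)=-\big\langle\cB\big(J_0-\bar J(x),\pa(J_0-\bar J(x))\big),\varphi_\si(x-\cdot)\big\rangle .
\]
We scale $B(x,\si)$ to the unit ball, and use the duality of $H^{1/2}$ and $H^{-1/2}$ and the fractional Poincar\'e inequality. After scaling back,
\[
|\cB(\bar J,\pa\bar J)(x)|\leq C\si^{-m}\int_{B(x,2\si)}\int_{B(x,2\si)}\frac{|J_0(y)-J_0(z)|^2}{|y-z|^{m+1}}\,dy\,dz .
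\]
Integration in $x$ gives at most
\[
C\int_{Q_1}\int_{|y-z|\leq4\si}\frac{|J_0(y)-J_0(z)|^2}{|y-z|^{m+1}}\,dy\,dz\leq K\si^{2s-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{et} in Theorem \ref{flowthm}]
Let $p=s+\frac12\in(1,\frac32)$. Let $\phi:\T\to[0,1]$ be a cut-off function which is supported in $Q_{3/4}$ and equal to one on $Q_{1/2}$. Put
\[
I^\si_l(t)=\int_\T\phi^l|N(J^\si(t))|^p,\qquad I_l(t)=\int_\T\phi^l|N(J(t))|^p,
\]
with $\phi^0=1$. By \eqref{bt}, all of these are at most $Ct^{-p/2}$. Lemma \ref{comm} and the bound $|N(J_\si)|\leq C/\si$ give
\[
I^\si_l(0)\leq K\si^{2s-1}\si^{1-p}=K\si^{s-1/2}\quad\text{for }l\geq2 .
\]
By \eqref{Nevo} and Lemma \ref{shift}, we may apply Lemma \ref{linear} to $w=N(J^\si)$ with $\de=C\ep$. We choose $\ep_0$ so small that $2\gamma<s-\frac12$. Then $\gamma+\frac p2<1$, and
\[
I^\si_l(t)\leq K(1+t/\si^2)^\gamma\si^{s-1/2}+K_l\int_0^t(t/\tau)^\gamma I^\si_{l-2}(\tau)\,d\tau .
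\]
The first term tends to zero with $\si$. By dominated convergence,
\[
I_l(t)\leq K_l\int_0^t(t/\tau)^\gamma I_{l-2}(\tau)\,d\tau .
\]
Since $\gamma$ does not depend on $l$, induction gives $I_{2k}(t)\leq K_kt^{k-p/2}$ for every $k$. So the norm of $N(J(t))$ in $L^p(Q_{1/2})$ decays faster than any power of $t$. By \eqref{bt}, each derivative of $N(J(t))$ grows at most like a power of $1/t$. The Gagliardo--Nirenberg inequality on $Q_{1/2}$ now gives \eqref{et}.
\end{proof}

\section{The gauge related solution}\label{gaugesec}
In this section and the next, linear maps are measured in the operator norm. By \eqref{bt} there is a $\kappa=C\ep$ such that
\begin{equation}\label{Vbounds}
|V|\leq\kappa t^{-1/2},\qquad|\pa V|\leq\kappa t^{-1},\qquad|\pa^2V|\leq\kappa t^{-3/2}.
\end{equation}
We assume $\kappa\leq\frac1{16}$. For $0\leq t\leq1$ put
\[
w_t(x)=\int_t^1|\pa V|(\Phi_\tau(x),\tau)\,d\tau .
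\]
Differentiating \eqref{ode} in $x$, we see that
\begin{equation}\label{DPhi}
|D\Phi_t|,\ |(D\Phi_t)^{-1}|\leq e^{w_t}\leq\min\{t^{-\kappa},e^{w_0}\}.
\end{equation}
The next lemma is our version of \cite[Theorem 7.1]{LS}.

\begin{lemma}\label{expint}
If $b>0$ and $(b+m)\kappa\leq\frac1{32}$, then $\int_\T e^{bw_0}<\infty$.
\end{lemma}
\begin{proof}
We have
\[
e^{bw_0}-1=b\int_0^1e^{bw_t}|\pa V|(\Phi_t,t)\,dt\leq b\int_0^1t^{-b\kappa}|\pa V|(\Phi_t,t)\,dt .
\]
We integrate over $\T$ and change variables, using $\det D\Phi_t\geq t^{m\kappa}$. By \eqref{dt}, the result is at most $Kb\int_0^1t^{-(b+m)\kappa-15/16}dt<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaugethm}]
Let $p=1+1/q$, and fix $1<p_1<p_2<p$ depending only on $q$. Below we use Lemma \ref{expint} for an exponent $b$ which depends only on $n$ and $q$. This determines $\ep_1$.

(i) By \eqref{Vbounds}, $|\Phi_t-\Phi_\tau|\leq2\kappa|\sqrt t-\sqrt\tau|$. From $W_t\circ\Phi_t=\mathrm{id}$ we get $\pa_tW_t=DW_t\cdot V$, which is bounded by $\kappa t^{-1/2-\kappa}$. So both families converge uniformly. The limits are continuous and inverse to one another.

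(ii) By \eqref{DPhi} and a change of variables,
\[
\int_\T\big(|D\Phi_t|^q+|DW_t|^q\big)\leq2\int_\T e^{(q+m)w_0}<\infty .
\]
The bound passes to the limits $\Phi_0$ and $W_0$.

(iii) By \eqref{flow} and \eqref{ode} we have $\pa_t\hat J(t)=\Phi_t^*E$. Note that $\Phi_t(Q_{1/4})\subset Q_{1/2}$. On $Q_{1/2}$, every derivative of $E$ and of $N$ decays faster than any power of $t$, by \eqref{Eform}, \eqref{bt} and \eqref{et}.

The derivatives of $\Phi_t$ and of $(D\Phi_t)^{-1}$ grow at most like powers of $1/t$. Indeed, $D^k\Phi_t$ solves a linear equation with coefficient $-\pa V$, whose inhomogeneous term is a polynomial in derivatives of $V$ and lower derivatives of $\Phi_t$. So this follows by induction from \eqref{bt} and \eqref{DPhi}.

Hence on $Q_{1/4}$ every derivative of $\pa_t\hat J(t)$ decays faster than any power of $t$, and $\hat J(t)$ converges smoothly to some $\hat J_0$. Likewise $N(\hat J(t))=\Phi_t^*N(J(t))\to0$. Thus $N(\hat J_0)=0$, and $\hat J_0$ has holomorphic coordinates by the theorem of Newlander and Nirenberg for smooth structures \cite{NN}.

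(iv) By \eqref{at} and \eqref{ct}, $J(t)\to J_0$ in $L^r$ for every $r<\infty$. Let $v$ be $\hat J_0$-holomorphic, and put $u_t=v\circ W_t$. On compact subsets of $\Phi_0(U)$,
\[
du_t\circ J(t)-\ii du_t=W_t^*\big(dv\circ(\hat J(t)-\hat J_0)\big)\to0\quad\text{in }L^q,
\]
and $du_t\to d(v\circ W_0)$ weakly in $L^q$. Hence $v\circ W_0$ is $J_0$-holomorphic.

Conversely, let $u\in W^{1,p}_\loc(\Phi_0(U))$ be $J_0$-holomorphic, and let $U'\Subset U$ be a ball. For small $t$ the sets $\Phi_t(U')$ lie in a fixed compact set $Y\subset\Phi_0(U)$. H\"older's inequality, \eqref{DPhi} and Lemma \ref{expint} give
\begin{equation}\label{compose}
\|e^{w_0}\,h\circ\Phi_t\|_{L^{p_1}(U')}\leq K\|h\|_{L^{p_2}(Y)}\quad\text{for all }h\in L^{p_2}(Y).
\end{equation}
So $v_t=u\circ\Phi_t$ is bounded in $W^{1,p_1}(U')$. Along a sequence $t\to0$ it converges to some $v$, weakly in $W^{1,p_1}$ and strongly in $L^{p_1}$. Moreover
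\[
dv_t\circ\hat J(t)-\ii dv_t=\Phi_t^*\big(du\circ(J(t)-J_0)\big),
\]
which tends to zero in $L^{p_1}(U')$ by \eqref{compose}. Thus $v$ is weakly $\hat J_0$-holomorphic, and hence holomorphic. Finally, along the same sequence,
\[
\int_{\Phi_t(U')}|u-v\circ W_t|\leq\int_{U'}|v_t-v|\,e^{mw_0}\to0 .
\]
So $u=v\circ W_0$ almost everywhere on $\Phi_0(U')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i) and (ii)]
Fix a point of $M$ and $q\geq2$. Choose smooth coordinates centred at the point, and a bound $a$ for $J$ near it. We scale a small cube to $Q_1$, and extend the components of $J$ from $Q_1$ to a map $J_0$ on $\T$ by even reflection in the faces.

The folding map $\R^m\to\overline{Q_1}$ is $1$-Lipschitz and piecewise isometric. Hence $J_0\in H^s(\T)$, and $[J_0]_*$ is at most a dimensional multiple of the largest mean oscillation of $J$ on subcubes of $Q_1$. Since $J\in\VMO_\loc$, we have $[J_0]_*\leq\ep_1$ if the original cube was small enough.

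Let $\zeta$ be a holomorphic chart of $\hat J_0$ near $W_0(0)$. By Theorem \ref{gaugethm}, $f=\zeta\circ W_0$ is a $J$-holomorphic homeomorphism near the given point, and $f,f^{-1}\in W^{1,q}_\loc$. Let $f'$ be another chart of this kind, for any point and any exponent. Then $f'\in W^{1,2}_\loc$, so $f'\circ f^{-1}$ is holomorphic by Theorem \ref{gaugethm} (iv). Therefore all these charts together form a holomorphic atlas. It contains charts for every $q$ near every point, which gives (i). Statement (ii) follows from Theorem \ref{gaugethm} (iv), on choosing $q$ with $1+1/q\leq p$.
\end{proof}

\section{An application}\label{appsec}
Here we prove Theorem \ref{main} (iii). We first show that $W_0$ is close to an affine map at every scale.

\begin{lemma}\label{affine}
Let $0<r\leq1$, $x\in\R^m$ and $A=DW_{r^2}(x)$. Then $|A|,|A^{-1}|\leq r^{-2\kappa}$, and
\[
\big|A^{-1}\big(W_0(y)-W_{r^2}(x)\big)-(y-x)\big|\leq C\ep r\quad\text{whenever }|y-x|\leq2r .
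\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{DPhi}. Let $t=r^2$ and $\Theta_\tau=\Phi_\tau\circ W_t$ for $t\leq\tau\leq1$, so that $\Theta_t=\mathrm{id}$ and $\Theta_1=W_t$. By \eqref{Vbounds}, $D\Theta_\tau$ and its inverse are bounded by $(\tau/t)^\kappa$. Also
\[
\pa_\tau\big((D\Theta_\tau)^{-1}D^2\Theta_\tau\big)=-(D\Theta_\tau)^{-1}\,\pa^2V(D\Theta_\tau,D\Theta_\tau).
\]
Hence
\[
|(DW_t)^{-1}D^2W_t|\leq\int_t^1\kappa\,\tau^{-3/2}(\tau/t)^{3\kappa}d\tau\leq C\ep/r .
\]
Integrating along segments, we get $|A^{-1}DW_t-I|\leq C\ep$ on $B(x,3r)$. It remains to note that $W_0(y)=W_t(y')$, where $y'=\Phi_t(W_0(y))$ satisfies $|y'-y|\leq2\kappa r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Fix a Riemannian metric on $M$ and a smooth embedding of $X$ into a Euclidean space. Let $\Pi$ be the nearest point projection onto $X$, and let $F:M\to X$ be the identity. With a radial mollifier $\varphi$ put
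\[
F_r(x)=\int_{T_xM}\varphi(\xi)\,F(\exp_x(r\xi))\,d\xi .
\]
We claim that $\Pi\circ F_r$ is a local diffeomorphism for small $r$.

We carry out the construction of Section \ref{gaugesec} in normal coordinates, on cubes so small that lengths agree with Euclidean lengths up to a factor $2$. The bound $a$ can then be taken uniform on $M$, and $\ep$ as small as we like. Finitely many of the rescaled cubes $Q_{1/16}$ cover $M$. We work in one of them, absorbing the scaling factor into $r$. There $F=Z\circ W_0$, where $Z:Q_{1/4}\to X$ is a smooth embedding. For small $r$ we have $F_r(x)=\int k_r(x,y)F(y)\,dy$, where $k_r$ is supported in $|x-y|\leq2r$, and
\[
\int k_r\,dy=1,\qquad\int|\pa_xk_r|\,dy\leq\frac Cr,\qquad\pa_x\int k_r(x,y)\,y\,dy=I+O(r).
\]

Fix $x$, let $A$ be as in Lemma \ref{affine}, and put $z=W_{r^2}(x)$ and $L=DZ(z)$. For $|y-x|\leq2r$, the lemma and Taylor's formula give
\[
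F(y)=Z(z)+LA\big(y-x+e(y)\big)+O(r^{2-4\kappa}),\qquad|e(y)|\leq C\ep r .
\]
It follows that $DF_r(x)=LA(I+G)+O(r^{1-4\kappa})$, where $|G|\leq\frac12$ if $\ep$ and $r$ are small. Furthermore $D\Pi(F_r(x))$ differs by $O(r^{1-2\kappa})$ from the orthogonal projection onto the image of $L$. So
\[
D(\Pi\circ F_r)(x)=LA(I+G)+O(r^{1-4\kappa}).
\]
The smallest singular value of the first term is at least a fixed multiple of $r^{2\kappa}$. Since $6\kappa<1$, the claim follows.

As $r\to0$, the maps $\Pi\circ F_r$ converge uniformly to $F$. For small $r$ they are therefore covering maps which are homotopic to a homeomorphism. Hence they are diffeomorphisms.
\end{proof}

\section{Counterexamples}\label{countersec}
The first example shows that the condition on the mean oscillation cannot be dropped.

\begin{thm}\label{inversion}
For $n\geq2$ there is a bounded almost complex structure $J$ on $\R^{2n}$ which lies in $W^{1,p}_\loc$ for every $p<2n$ and satisfies $N(J)=0$, such that every continuous $J$-holomorphic function on a ball around the origin is constant.
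\end{thm}
\begin{proof}
Let $J$ be the pullback of $J_{\rm st}$ by the inversion $x\mapsto x/|x|^2$. Away from the origin it is smooth, integrable and homogeneous of degree zero. So $|\pa J|\leq C/|x|$, and $N(J)=0$ almost everywhere. A function as in the statement corresponds to a bounded holomorphic function on the complement of a ball in $\C^n$. It is constant by the theorems of Hartogs and Liouville.
\end{proof}

The second example is built from a continuous holomorphic function with a non-removable Cantor set of singularities, and a quasiconformal map which shrinks this set. Planar constructions of this type are well known, see \cite{IM,AIM}.

\begin{thm}\label{cantor}
For $n\geq2$ there is an almost complex structure $J\in C^0\cap W^{1,1}_\loc\cap H^{1/2}_\loc$ on $\C^n$ with $N(J)=0$, and a Cantor set $S\subset\C$, such that the following holds. Write the coordinates as $(z,w,z^3,\dots,z^n)$. Any $J$-holomorphic function which lies in $W^{1,p}$ for some $p>1$ near a point of $S\times\C^{n-1}$ is independent of $w$ near that point. In particular no $J$-holomorphic chart of this class exists there.
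\end{thm}
\begin{proof}
\emph{The Cantor sets.} Let $c_1,\dots,c_{16}\in\C$ be the points with real and imaginary parts in $\{\pm0.15,\pm0.45\}$. The closed discs of radius $\frac18$ around them are disjoint and lie in $B(0,\frac45)$. For a large fixed $k_0$ put
\[
\lambda_k=(1+k/k_0)^2,\qquad r_k=16^{-k}\lambda_k^{-1},\qquad R_k=16^{-k}\lambda_k .
\]
Generation zero is the closed unit disc. A disc $D$ of generation $k$, with centre $z_D$ and radius $r_k$, has as children the discs with centres $z_i=z_D+r_kc_i$ and radius $r_{k+1}$. Let $S$ be the limit set, and let $A_k$ be the union of the discs of generation $k$ with their children removed. Using $R_k$ in place of $r_k$, we define in the same way centres $z_D'$ and sets $S'$ and $A_k'$.

\emph{The quasiconformal map.} Let $\chi$ be smooth, with $\chi=1$ on $[0,\frac1{12}]$ and $\chi=0$ on $[\frac19,\infty)$. Put $\eta_k=2\log(\lambda_{k+1}/\lambda_k)\leq4/(k_0+k)$. Let $\Psi$ be the identity outside the unit disc, and on $A_k\cap D$ let
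\[
\Psi(z)=z_D'+\lambda_k^2(z-z_D)+\lambda_k^2\sum_{i=1}^{16}\big(e^{\eta_k\chi(|z-z_i|/r_k)}-1\big)(z-z_i).
\]
This is a homothety, modified by a radial stretching in an annulus around each child. The formulas for consecutive generations agree near the boundary circles.

For large $k_0$, the map $\Psi$ is a diffeomorphism from $\C\setminus S$ to $\C\setminus S'$ which takes $A_k$ to $A_k'$. It is the uniform limit of the uniformly quasiconformal maps obtained by stopping after finitely many generations. So it extends to a quasiconformal homeomorphism of $\C$. Its Beltrami coefficient $\mu=\Psi_{\bar z}/\Psi_z$ satisfies $|\mu|\leq\frac12$, and
\begin{equation}\label{mubounds}
|\mu|+r_k|\pa\mu|\leq C\eta_k,\qquad|D\Psi|\leq C\lambda_k^2\quad\text{on }A_k .
\end{equation}
In particular $\mu$ is continuous if we put $\mu=0$ on $S$. From now on constants may depend on $k_0$.

\emph{The holomorphic function.} Let $\varrho$ be the probability measure on $S'$ which gives mass $16^{-k}$ to each disc of generation $k$. For a small $c>0$ put
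\[
F(\zeta)=c\int\frac{d\varrho(\xi)}{\zeta-\xi},\qquad\nu=F\circ\Psi .
\]
Let $\zeta\in A_k'$. Sorting the points of $S'$ by the last generation $j\leq k$ in which they share a disc with $\zeta$, we find
\[
|F'(\zeta)|\leq C\sum_{j\leq k}16^{-j}R_j^{-2}\leq C16^k\lambda_k^{-2}.
\]
With \eqref{mubounds} this gives $r_k|\pa\nu|\leq C/\lambda_k$ on $A_k$. Summing over the generations $j\geq k$, we see that the oscillation of $\nu$ on a disc of generation $k$ is at most $C/(k+1)$. So $\nu$ and $F$ extend continuously to $\C$, and $|\nu|\leq\frac12$ for small $c$. The set $S'$ has area zero, and $F_{\bar\zeta}=c\pi\varrho$ in the sense of distributions. Hence $F$ is not holomorphic near any point of $S'$.

\emph{Regularity.} Let $h$ be $\mu$ or $\nu$. Its oscillation on each disc of generation $k$ is at most $C/(k+1)$, and $r_k|\pa h|\leq C/(k+1)$ on $A_k$. Define a smooth function $h_k$ by replacing $h$, in each disc $D$ of generation $k$, by $(1-\psi_D)h+\psi_Dh(z_D)$. Here $\psi_D$ is a standard cut-off function supported in $D$ and equal to one on the concentric disc of radius $\frac45r_k$.

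Then $h_k\to h$ uniformly. The difference $f_k=h_{k+1}-h_k$ is supported in a set of area $C16^kr_k^2$, and $|f_k|+r_k|\pa f_k|\leq C/(k+1)$. Since $16^kr_k\leq C(k+1)^{-2}$, we obtain
\[
\|f_k\|_{W^{1,1}}\leq\frac C{(k+1)^3},\qquad\|f_k\|_{H^{1/2}}\leq\|f_k\|_{L^2}^{1/2}\|f_k\|_{H^1}^{1/2}\leq\frac C{(k+1)^2}.
\]
Both bounds are summable. So $\mu$ and $\nu$ lie in $W^{1,1}_\loc\cap H^{1/2}_\loc$.

\emph{The structure.} Let $J$ be the almost complex structure whose $(1,0)$-forms are spanned by
\[
dz+\mu(z)\,d\bar z,\qquad dw+\nu(z)\,d\bar w,\qquad dz^3,\dots,dz^n .
\]
It is a smooth function of $(\mu,\nu)$, and so it has the stated regularity. Away from the null set $S\times\C^{n-1}$ it has the holomorphic coordinates
\begin{equation}\label{badchart}
\big(\Psi(z),\ w+\nu(z)\bar w,\ z^3,\dots,z^n\big).
\end{equation}
Hence $N(J)=0$ almost everywhere, and therefore also as a distribution.

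Let $u\in W^{1,p}$ be $J$-holomorphic near a point whose first coordinate is $z_0\in S$. Then
\[
u_{\bar z}=\mu u_z,\qquad u_{\bar w}=\nu u_w .
\]
The coefficients depend only on $z$, so we may mollify $u$ in the other variables. For each fixed value of those variables, $u_w$ and $u_{\bar w}$ are then $W^{1,p}$ solutions of the Beltrami equation with coefficient $\mu$.

On a small disc around $z_0$, the coefficient $\mu$ is as small as we like. There such solutions lie in $W^{1,2}_\loc$, and by Stoilow factorisation they are holomorphic functions of $\Psi$; see \cite[Chapter 5]{AIM}. So $u_w=\alpha\circ\Psi$ and $u_{\bar w}=\beta\circ\Psi$ with $\alpha,\beta$ holomorphic, and $\beta=F\alpha$. If $\alpha\not\equiv0$, then $F$ is meromorphic and continuous, hence holomorphic, near $\Psi(z_0)\in S'$. This is impossible. Thus $u_w=u_{\bar w}=0$, and the same follows for the original function.
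\end{proof}

\begin{rmk}
Theorem \ref{cantor} does not exclude charts which are only in $W^{1,1}$, and \eqref{badchart} is such a chart. But these charts are not holomorphically compatible. Adding $\nu(z)$ to the second component of \eqref{badchart} gives another one, and the transition map $(\zeta,\xi,\dots)\mapsto(\zeta,\xi+F(\zeta),\dots)$ is not holomorphic.
\end{rmk}

\appendix
\section{A linear estimate}\label{linapp}
The following lemma combines an $L^p$ energy estimate with the integrating factor of \cite[Lemma C.1]{LS}.

\begin{lemma}\label{linear}
Let $1<p\leq2$, $0<\de\leq1$, $\si>0$ and $\theta=t+\si^2$. Let $g^{ij}$ be smooth and symmetric on $\T\times[0,1]$, with eigenvalues in $[\Lambda^{-1},\Lambda]$ and $|\pa g^{ij}|\leq\de\theta^{-1/2}$. Let $w$ be a smooth vector valued function with
\[
|\pa_tw-g^{ij}\pa_i\pa_jw|\leq\de\theta^{-1/2}|\pa w|+\de\theta^{-1}|w| .
\]
For a smooth $\phi:\T\to[0,1]$ put $I_l(t)=\int_\T\phi^l|w(t)|^p$. Then, for all $l\geq2$,
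\[
I_l(t)\leq(1+t/\si^2)^\gamma I_l(0)+c_1l^2\sup|\pa\phi|^2\int_0^t(t/\tau)^\gamma I_{l-2}(\tau)\,d\tau ,
\]
where $\gamma=c_1\de$ and $c_1$ depends only on $n$, $\Lambda$ and $p$.
\end{lemma}
\begin{proof}
Let $\rho=(|w|^2+\eta)^{1/2}$ with $\eta>0$. As a function of $w$, the quantity $\rho^p$ has gradient at most $p\rho^{p-1}$ and Hessian at least $p(p-1)\rho^{p-2}$. Integrating by parts, we find with $c=c(n,\Lambda,p)$ that
\begin{align*}
\frac d{dt}\int\phi^l\rho^p\leq{}&-\frac1c\int\phi^l\rho^{p-2}|\pa w|^2+\frac{c\de}\theta\int\phi^l\rho^p\\
&+c\int\big(\de\theta^{-1/2}\phi^l+l\phi^{l-1}|\pa\phi|\big)\rho^{p-1}|\pa w| .
\end{align*}
By Young's inequality,
\[
\frac d{dt}\int\phi^l\rho^p\leq\frac\gamma\theta\int\phi^l\rho^p+c_1l^2\sup|\pa\phi|^2\int\phi^{l-2}\rho^p .
\]
We multiply by $\theta^{-\gamma}$, integrate in time and let $\eta\to0$. The claim follows, because $(t+\si^2)/(\tau+\si^2)\leq t/\tau$ for $\tau\leq t$.
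\end{proof}

\end{document}
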